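\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\II}{I\!\!I}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Hessian quotient equations without subsolutions]{On Neumann problems for Hessian quotient equations on compact manifolds without subsolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In this paper, we solve the Hessian quotient equations $\sigma_k/\sigma_l$, for all $k$ and $l$, on compact Riemannian manifolds which are closed or have strictly convex boundary, with a Neumann condition in the second case. We assume only that one admissible function satisfies the boundary condition. No subsolution and no curvature condition is needed. For closed manifolds this answers a question going back to Delano\"e and Urbas. We replace the $\mathcal C$-subsolution by an average of spherical means of the solution over many scales. The method applies to a class of concave operators whose ellipticity decays at most quadratically in each eigenvalue, and we show that this rate is optimal.
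\end{abstract}

\section{Introduction}

Let $(\overline M,g)$ be a compact connected Riemannian manifold of dimension $n\ge2$ with interior $M$ and smooth, possibly empty, boundary $\partial M$. Let $\chi$ be a smooth symmetric $(0,2)$-tensor. In this paper, we look for a function $u$ and a constant $c$ which solve
\begin{equation}\label{main}
\left\{
\begin{aligned}
&F(\chi+\nabla^2u)=e^{\psi(x)+c}\quad&&\text{in } M,\\
&u_\nu=\phi(x)&&\text{on }\partial M.
\end{aligned}\right.
\end{equation}
Here $\nu$ is the inner unit normal, and the second line is void if $\partial M=\emptyset$. Our main examples are the operators
\begin{equation}\label{quot}
F(A)=\left(\frac{\sigma_k(\lambda(A))}{\sigma_l(\lambda(A))}\right)^{\frac1{k-l}},\qquad 0\le l<k\le n,\quad k\geq2,
\end{equation}
defined on the cone $\Gamma_k=\{A:\sigma_j(\lambda(A))>0\text{ for }1\le j\le k\}$. Eigenvalues are taken with respect to $g$. We call $u$ \emph{admissible} if $\chi+\nabla^2u$ lies in the cone of $F$ at every point of $\overline M$.

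On uniformly convex domains in $\mathbb R^n$, with $\chi=0$, Neumann problems were solved by Lions--Trudinger--Urbas \cite{LTU} for Monge--Amp\`ere equations, by Ma--Qiu \cite{MQ} and Qiu--Xia \cite{QX} for $k$-Hessian equations, and by Chen--Zhang \cite{CZ} for Hessian quotients. Recently, Lyu \cite{Lyu} treated $k$-Hessian equations with rough data, and gave singular examples on nonconvex domains. On manifolds, Guan--Xiang \cite{GX} studied general operators under subsolution hypotheses, with existence when $\partial M$ is umbilic and $g$ is locally conformally flat near it. Guo \cite{Guo} solved \eqref{main} for $l=0$ when $g$ has non-negative sectional curvature and $\partial M$ is strictly convex. For closed manifolds, see Li \cite{Li}, Delano\"e \cite{Del}, Urbas \cite{Urb}, Guan \cite{Guan} and Sz\'ekelyhidi \cite{Sze}.

The general theory on manifolds rests on a \emph{$\mathcal C$-subsolution} \cite{Guan,Sze}. This is an admissible function $\underline u$ such that, for every unit tangent vector $e$,
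\begin{equation}\label{Csub}
\lim_{t\to\infty}F(\chi+\nabla^2\underline u+t\,e\otimes e)>e^{\psi+c}.
\end{equation}
For $l=0$ the limit is infinite, so \eqref{Csub} is automatic. For $l\ge1$ the limit is finite, and \eqref{Csub} is a condition involving the unknown constant $c$. Every solution satisfies it, and Guo--Song \cite{GS} used it to characterize solvability on closed manifolds. For the complex analogue of \eqref{quot} the condition can fail, as it does for the $J$-equation \cite{SW}.

Whether real Hessian quotient equations have such an obstruction is a question going back to Delano\"e and Urbas; see \cite{Sro}. Sroka \cite{Sro} showed that there is none on closed surfaces, and Guan--Sroka \cite{GuS} proved a Jacobi inequality for $k=n$. Interior Hessian estimates are known in some cases with $k-l\le2$ \cite{Lu,Fung}, but Lu \cite{Lu} showed that they fail for $\sigma_n/\sigma_l$ with $l\le n-3$. We know of no earlier answer for general $k$ and $l$, even on closed manifolds. We prove that there is never an obstruction.

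\begin{theorem}\label{thm1}
Let $F$ be given by \eqref{quot}. Suppose $\partial M$ is empty or strictly convex, and there exists an admissible $\underline u\in C^\infty(\overline M)$ with $\underline u_\nu=\phi$ on $\partial M$. Then for every $\psi\in C^\infty(\overline M)$ there is a unique constant $c$ such that \eqref{main} has an admissible solution $u\in C^\infty(\overline M)$. The solution is unique up to an additive constant.
\end{theorem}

The existence of $\underline u$ is clearly necessary. No assumption is made on the curvature of $g$. On a closed manifold one may take, for example, $\chi=g$ and $\underline u=0$.

The proof uses only a few properties of $F$. Let $\Gamma$ be an open convex cone of symmetric matrices, invariant under orthogonal conjugation, with $\Gamma_n\subset\Gamma\subset\Gamma_2$. Let $F(A)=f(\lambda(A))$ belong to $C^\infty(\Gamma)\cap C(\overline\Gamma)$, and write $f_i=\partial f/\partial\lambda_i$. We assume that
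\begin{equation}\label{H0}
\begin{gathered}
F\text{ is concave and homogeneous of degree one,}\\
F>0\text{ in }\Gamma,\qquad F=0\text{ on }\partial\Gamma.
\end{gathered}
\end{equation}
We also assume that there are constants $c_*>0$, and $c_\delta>0$ for each $\delta>0$, such that for all $i$,
\begin{align}
f_i&\ge c_*\,\frac{f^2}{f^2+\lambda_i^2},\label{H1}\\
f_i&\ge c_\delta\sum_jf_j\qquad\text{whenever }\min_j\lambda_j\le-\delta|\lambda|.\label{H2}
\end{align}
Condition \eqref{H2} is void when $\Gamma=\Gamma_n$.

\begin{theorem}\label{thm2}
Theorem \ref{thm1} holds for every $F$ satisfying \eqref{H0}--\eqref{H2}.
\end{theorem}

The quadratic rate in \eqref{H1} cannot be weakened. For $\alpha>0$, the operator $F_\alpha(A)=(\tr A^{-\alpha})^{-1/\alpha}$ on $\Gamma_n$ satisfies \eqref{H0}, and $f_i=(f/\lambda_i)^{1+\alpha}$. It satisfies \eqref{H1} exactly when $\alpha\le1$, and $F_1=\sigma_n/\sigma_{n-1}$.

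\begin{theorem}\label{thm3}
For every $\alpha>1$ there are a smooth metric $g$ and a smooth function $\psi$ on the torus $\mathbb T^n$ such that $F_\alpha(g+\nabla^2u)=e^{\psi+c}$ has no smooth admissible solution for any $c$.
\end{theorem}

The main point is the second-order estimate. On a closed manifold, we insert into the test function a multiple of
\begin{equation}\label{idea}
\int_{r_1}^{r_2}(S_ru-u)\,\frac{dr}{r^2},
\end{equation}
where $S_ru(x)$ is the mean of $u$ over the geodesic sphere of radius $r$ about $x$. Let $N=\log(r_2/r_1)$. When the linearized operator is applied to \eqref{idea}, the errors from $\psi$, $\chi$ and the curvature are of order $N$. Where that operator degenerates, \eqref{H1} gives a gain comparable to the reciprocal of the radial second derivative of $u$ at nearby points. The integral of this derivative along a geodesic is bounded, so the total gain is much larger than $N$. Thus \eqref{idea} does the work of $\underline u-u$ for a $\mathcal C$-subsolution $\underline u$. Averaging by the exponential map is a classical way to regularize; see for instance \cite{Dem}. What we add is the sum over scales and the resulting gain.

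The paper is arranged as follows. Section \ref{pre} contains the algebraic lemmas, and Section \ref{osc} the oscillation and gradient bounds. In Section \ref{sub} we construct the substitutes for a $\mathcal C$-subsolution, in the interior and near the boundary. Sections \ref{nn} and \ref{C2} give the second-order estimates. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{exist}, and Theorem \ref{thm3} in Appendix \ref{app}.

\section{Preliminaries}\label{pre}

For symmetric matrices we write $A:B=\tr(AB)$, $|A|^2=A:A$, $A(X,Y)=\langle AX,Y\rangle$ and $\lambda^-(A)=\max\{0,-\lambda_{\min}(A)\}$. The matrix $F'(A)=(F^{ij}(A))$ commutes with $A$ and has eigenvalues $f_i>0$. By \eqref{H0} and $\Gamma\subset\Gamma_2$, for $A,V\in\Gamma$ we have
\begin{equation}\label{basic}
F'(A):A=F(A),\quad F'(A):V\ge F(V),\quad \tr F'(A)\ge F(I),\quad |A|\le\tr A.
\end{equation}
Moreover, $F(A+V)\ge F(A)+F(V)$ on $\overline\Gamma$.

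\begin{lemma}\label{alg}
The operators \eqref{quot} satisfy \eqref{H0}--\eqref{H2} on $\Gamma_k$.
\end{lemma}

\begin{proof}
Condition \eqref{H0} and the positivity of $f_i$ are classical \cite{CNS,Tru}. Fix $i$, and let $\lambda|i$ be $\lambda$ with its $i$-th entry deleted. Put $q_j=\sigma_j(\lambda|i)/\sigma_{j-1}(\lambda|i)$ for $1\le j\le k$. Then $q_j>0$ for $j<k$, and $\sigma_j(\lambda)=\sigma_{j-1}(\lambda|i)(\lambda_i+q_j)$. Newton's inequalities give $q_{j+1}\le\frac j{j+1}q_j$.

Suppose $l\ge1$. Then $q_k\le\frac lkq_l$, and
\[
f^{k-l}=\frac{\lambda_i+q_k}{\lambda_i+q_l}\,q_l\cdots q_{k-1},\qquad
\frac{f_i}f=\frac{q_l-q_k}{(k-l)(\lambda_i+q_k)(\lambda_i+q_l)}.
\]
The first formula gives $f\le q_l$. If $q_k>2|\lambda_i|$, it also gives $f^{k-l}\ge\frac13q_k^{k-l}$. Hence $\lambda_i+q_k\le3(|\lambda_i|+f)$ in all cases, and
\[
\frac{f_i}f\ge\frac1{k(\lambda_i+q_k)}\cdot\frac{q_l}{|\lambda_i|+q_l}\ge\frac{f}{3k(|\lambda_i|+f)^2}.
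\]
If $l=0$, then $f^k=(\lambda_i+q_k)q_1\cdots q_{k-1}$ and $f_i/f=1/(k(\lambda_i+q_k))$, and the same bound follows. This proves \eqref{H1}.

For \eqref{H2}, by homogeneity and compactness it suffices to show that $\sigma_l>0$ and $\partial_i(\sigma_k/\sigma_l)>0$ at every $\lambda\in\partial\Gamma_k$ with a negative entry. Since $\sigma_k(\lambda)=0$, both follow once $\sigma_{k-1}(\lambda|i)>0$ for all $i$. Suppose $\sigma_{k-1}(\lambda|i)=0$. Then also $\sigma_k(\lambda|i)=0$. If two consecutive coefficients of a real-rooted polynomial vanish, then so do all those of lower degree. So $\lambda|i$ has at most $k-2$ nonzero entries, and $\sigma_j(\lambda)=0$ for $j\geq k$. Thus all $\sigma_j(\lambda)$ are non-negative, and $\lambda$ has no negative entry. This is a contradiction.
\end{proof}

The next lemma is a convenient form of the usual concavity estimate for off-diagonal third derivatives, as used in \cite{Urb,Guan,Sze}.

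\begin{lemma}\label{rot}
If $A\in\Gamma$, $H$ is symmetric and $J$ is skew-symmetric, then
\[
F''(A)(H,H)\le F'(A):\big(2[J,H]+[J,[J,A]]\big).
\]
\end{lemma}

\begin{proof}
Differentiate $F(A+tH)=F\big(e^{tJ}(A+tH)e^{-tJ}\big)$ twice at $t=0$, and use $F''\le0$ on the right side.
\end{proof}

If $\partial M\ne\emptyset$, strict convexity means that $\II(X,X):=-g(\nabla_X\nu,X)\ge\kappa|X|^2$ on $T\partial M$ for some $\kappa>0$. We fix a smooth function $d$, positive in $M$, such that $\{d\le d_0\}$ is a collar of $\partial M$ on which $d$ is the distance to $\partial M$ and
\begin{equation}\label{dist}
\nabla^2d\le-\tfrac\kappa2\,(g-\nabla d\otimes\nabla d).
\end{equation}

Replacing $\chi$ by $\chi+\nabla^2\underline u$ and $u$ by $u-\underline u$, we may assume that $\phi=0$ and $\chi-\epsilon_0g\in\Gamma$ for some $\epsilon_0>0$. In Sections \ref{osc}--\ref{C2}, $F$ satisfies \eqref{H0}--\eqref{H2}, and $u\in C^\infty(\overline M)$ is an admissible solution of
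\begin{equation}\label{eq}
F(U)=\Psi(x),\qquad U:=\chi+\nabla^2u,\qquad u_\nu|_{\partial M}=0,\qquad\int_Mu=0,
\end{equation}
where $\Lambda^{-1}\le\Psi\le\Lambda$ and $\|\Psi\|_{C^2}\le\Lambda$. Constants $C, C_1,\dots$ depend only on $(\overline M,g)$, $\chi$, $F$, $\Lambda$ and the parameters indicated. They never depend on $u$. By \eqref{H1},
\begin{equation}\label{star}
F'(A)\ge C^{-1}(I+A^2)^{-1}\qquad\text{whenever }F(A)\ge\Lambda^{-1}.
\end{equation}

\section{Oscillation bounds}\label{osc}

We use the two-point method of Ishii--Lions \cite{IL}. The modulus and the averaging over reflections are those of Lyu \cite[Lemma 2.1]{Lyu}, who treats Euclidean domains.

\begin{theorem}\label{grad}
We have $\|u\|_{C^1(\overline M)}\le C$.
\end{theorem}

\begin{proof}
Let $D=\operatorname{diam}\overline M$. Define $h$ by $h(0)=0$ and $h'(r)=Ae^{-\beta\sqrt r}$. Suppose $u(x)-u(y)-h(\operatorname{dist}(x,y))$ has a positive maximum at $(x,y)$. By strict convexity, a shortest path from $y$ to $x$ is a geodesic which can meet $\partial M$ only at its end points, and does so transversally. If $x$ or $y$ were on $\partial M$, moving it along $\nu$ would shorten the path to first order without changing $u$ to first order. So the geodesic lies in $M$.

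Let $r$ be its length and $e$ its unit tangent, and identify tangent spaces along it by parallel transport. Put $q=h'(r)$ and $s=-h''(r)=\beta q/(2\sqrt r)$. We vary the geodesic by the field which interpolates linearly between $Y$ at $y$ and $X$ at $x$. The second variation formula gives
\[
\nabla^2u(x)(X,X)-\nabla^2u(y)(Y,Y)\le-s\langle X-Y,e\rangle^2+\frac qr|(X-Y)^\perp|^2+Cq(|X|^2+|Y|^2).
\]
Let $\vartheta=sr/(2(sr+q))\le\frac12$. Let $v=\sqrt{1-\vartheta}\,e\pm\sqrt\vartheta\,e_j$, where $e_1,\dots,e_{n-1}$ is an orthonormal basis of $e^\perp$. Taking $X=R_vY$ with $R_v=I-2v\otimes v$, we obtain
\[
\nabla^2u(y)\ge R_v\nabla^2u(x)R_v+2s\,v\otimes v-CqI.
\]
Now average over the $2(n-1)$ choices of $v$. The mean of $v\otimes v$ is at least $\frac\vartheta{n-1}I$, and the mean $\overline U$ of $R_vU(x)R_v$ lies in $\Gamma$. Therefore
\[
U(y)\ge\overline U+\Big(\frac{\beta^2q}{(n-1)(4+2\beta\sqrt D)}-Cq-C\Big)I.
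\]
Fix $\beta$ so large that the bracket is at least $q-C$. Since $q\ge Ae^{-\beta\sqrt D}$, for large $A$ we get $F(U(y))\ge(q-C)F(I)>\Lambda$, a contradiction. Hence $|u(x)-u(y)|\le A\operatorname{dist}(x,y)$.
\end{proof}

From now on $F^{ij}=F^{ij}(U)$, $L=F^{ij}\nabla_i\nabla_j$, $\langle X,Y\rangle_F=F^{ij}X_iY_j$, and
\[
\cF=\sum f_i,\qquad\cP=\sum f_i(1+|\lambda_i|),\qquad\cQ=\sum f_i\lambda_i^2 .
\]
Thus $F(I)\le\cF\le\cP\le2(\cF+\cQ)$. Differentiating \eqref{eq} and commuting derivatives gives $|L\nabla u|\le C\cF$. Together with \eqref{basic}, this yields
\begin{equation}\label{Lu}
L(-u)\ge\epsilon_0\cF-\Lambda,\qquad L|\nabla u|^2\ge\cQ-C\cF,\qquad\big|\nabla|\nabla u|^2\big|_F^2\le C(\cF+\cQ).
\end{equation}
If $E$ is a tensor field which is affine in $\nabla u$, with fixed smooth coefficients, then
\begin{equation}\label{LE}
|E|\le C,\qquad|\nabla_XE|\le C(|X|+|UX|),\qquad|LE|\le C\cP.
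\end{equation}
This applies in particular to
\[
p:=\langle\nabla u,\nabla d\rangle,
\]
which vanishes on $\partial M$ and satisfies $|\nabla p|_F^2\le C(\cF+\cQ)$.

\section{Substitutes for $\mathcal C$-subsolutions}\label{sub}

The first lemma gives a quantitative form of the inequality $F'(A):V\ge F(V)$ when $F'(A)$ is nearly degenerate.

\begin{lemma}\label{gain}
Let $a=F'(A)$ with $A\in\Gamma$, and suppose $a(e,e)\le\theta$ for a unit vector $e$. Let $V\in\Gamma$ with $F(V)\ge\Lambda^{-1}$. Put $G=a:V-F(V)\ge0$ and $\widehat V=(I+V^2)^{1/2}$.
\begin{enumerate}
\item For every vector $\omega$, we have $\langle e,\omega\rangle^2\le C(G+\sqrt\theta)\,\widehat V(\omega,\omega)$.
\item For every $\delta\in(0,1]$ there are $\theta_\delta>0$ and $C_\delta$ such that $\theta\le\theta_\delta$ implies
$\widehat V\le V+(1+2\delta|V|+C_\delta G)I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau>0$ let $V_\tau=V+\tau\,e\otimes e\in\Gamma$. By \eqref{basic}, $F(V_\tau)\le a:V_\tau\le F(V)+G+\tau\theta$. By concavity,
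\begin{equation}\label{g1}
G+\tau\theta\ge F(V_\tau)-F(V)\ge\tau F'(V_\tau)(e,e).
\end{equation}

(1) Let $z=(V-iI)^{-1}e\in\mathbb C^n$, $m=e^Tz$ and $h=\widehat V^{-1}(e,e)$. Diagonalizing $V$, we see that $|m|\le h\le|z|$. Also $(V_\tau-iI)z=(1+\tau m)e$. Hence \eqref{star} gives
\[
F'(V_\tau)(e,e)\ge C^{-1}|(V_\tau-iI)^{-1}e|^2=\frac{|z|^2}{C|1+\tau m|^2}\ge\frac{h^2}{C(1+\tau h)^2}.
\]
If $h\ge\sqrt\theta$, we take $\tau=1/h$ in \eqref{g1} and obtain $h\le C(G+\sqrt\theta)$. This bound is trivial if $h<\sqrt\theta$. By the Cauchy--Schwarz inequality, $\langle e,\omega\rangle^2\le h\,\widehat V(\omega,\omega)$.

(2) We have $\widehat V\le V+(1+2\lambda^-(V))I$, so we may assume $\lambda^-(V)>\delta|V|$. Take $\tau=\delta|V|/2$. Then $\lambda^-(V_\tau)\ge\delta|V_\tau|/3$, and \eqref{H2} gives $F'(V_\tau)(e,e)\ge c_{\delta/3}F(I)=:2\theta_\delta$. By \eqref{g1}, $G\ge\tau\theta_\delta$. So $\lambda^-(V)\le|V|\le 2G/(\delta\theta_\delta)$.
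\end{proof}

The following proposition is the key step. Its alternative is the one which a $\mathcal C$-subsolution provides in \cite{Guan,Sze,Guo}.

\begin{proposition}\label{key}
Let $M'\subset M$ be compact and $K>0$. There are constants $\theta>0$ and $C'$, depending also on $M'$ and $K$, and a function $w\in C^\infty(\overline M)$ vanishing near $\partial M$, such that $\|w\|_{C^1}\le C'$ and $Lw\ge-\cF$ on $\overline M$. Moreover, at each point of $M'$,
\[
\text{either}\quad Lw\ge K-\cF\qquad\text{or}\quad(F^{ij})\ge\theta I.
\]
\end{proposition}

\begin{proof}
Fix $\zeta_0\in C_c^\infty(M)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ near $M'$. Let $\zeta=\zeta_0^2$, so that $|\nabla\zeta|^2\le C\zeta$. Fix $r_0\le1$ so small that balls of radius $2r_0$ centered near $\operatorname{supp}\zeta$ are normal balls contained in $M$. We shall decrease $r_0$ once below. Write
\[
S_\rho h(x)=\int_{|\omega|=1}h(\exp_x\rho\omega)\,d\omega,
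\]
where $d\omega$ is the uniform probability measure on the unit sphere of $T_xM$. For $0<r_1<r_2\le r_0$ with $N:=\log(r_2/r_1)\ge1$, define
\[
v(x)=\int_{r_1}^{r_2}\big(S_{r\zeta(x)}u(x)-u(x)\big)\frac{dr}{r^2},
\]
with $v=0$ outside $\operatorname{supp}\zeta$. Since $S_\rho u(x)$ is smooth in $(\rho,x)$ and even in $\rho$, the function $v$ is $\zeta^2$ times a smooth function. In particular $Lv=0$ where $\zeta=0$. By Theorem \ref{grad}, $\|v\|_{C^1}\le C/r_1$. In this proof constants may depend on $\zeta$, but not on $r_1$ or $r_2$.

\medskip
\noindent{\bf Step 1:} \emph{The error terms.}
Fix $x_0$ with $\zeta(x_0)>0$. For $z\in T_{x_0}M$ define a skew-symmetric map by
\[
J_z\omega=\zeta^{-1}\big(\langle\nabla\zeta,\omega\rangle z-\langle z,\omega\rangle\nabla\zeta\big),
\]
with $\zeta$ and $\nabla\zeta$ evaluated at $x_0$. For $x=\exp_{x_0}z$, let $\omega(x)$ be the radial parallel transport of $e^{J_z}\omega$ to $x$. The map $\omega\mapsto\omega(x)$ is an isometry. So near $x_0$,
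\[
S_{r\zeta(x)}u(x)=\int u\circ\Phi(x)\,d\omega,\qquad\Phi(x)=\exp_x(rX(x)),\qquad X(x)=\zeta(x)\omega(x).
\]
At $x_0$ we have
\[
\nabla_zX=\langle\nabla\zeta,\omega\rangle z+\big(\langle\nabla\zeta,z\rangle\omega-\langle z,\omega\rangle\nabla\zeta\big).
\]
Thus $\nabla X=\gamma I+J$, where $J$ is skew-symmetric and $|\gamma|+|J|\le C\sqrt\zeta$. Also $|\nabla^2X|\le C(1+|\nabla\zeta|^2/\zeta)\le C$ at $x_0$.

Let $y=\Phi(x_0)$, and identify $T_yM$ with $T_{x_0}M$ by parallel transport. The Jacobi equation along the geodesic of length $r\zeta$ from $x_0$ to $y$ gives
\[
d\Phi=I+r\nabla X+O(r^2\zeta^2)=(1+r\gamma)R+O(r^2\zeta),\qquad R=e^{rJ}\in O(n).
\]
The Hessian of $\Phi$ at $x_0$ depends smoothly on $r$ and on the $2$-jet of $X$, and it vanishes for $r=0$. So it is $O(r)$. With $V=R^TU(y)R$, we conclude that at $x_0$,
\[
\chi+\nabla^2(u\circ\Phi)=(1+r\gamma)^2V+O\big(r+r^2\zeta|U(y)|\big).
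\]
Let $a=F'(U(x_0))$ and $G=G(r,\omega)=a:V-F(V)\ge0$. We have $F(V)=\Psi(y)$ and $a:U(x_0)=\Psi(x_0)$. Taking $r_0$ so small that $(1+r\gamma)^2\ge\frac12$, we get
\begin{equation}\label{k1}
L(u\circ\Phi-u)(x_0)\ge\tfrac12G-C\cF\big(r+r^2\zeta|U(y)|\big).
\end{equation}

Since $|U|\le\Delta u+C$, the divergence theorem and Theorem \ref{grad} give $\int_{B_\rho(x_0)}|U|\le C\rho^{n-1}$ for $\rho\le r_0$. Hence $\int_{\rho/2}^\rho S_t|U|(x_0)\,dt\le C$. Summing over dyadic intervals,
\begin{equation}\label{k2}
\int_{r_1}^{r_2}\!\!\int\zeta|U(y)|\,d\omega\,dr=\int_{r_1\zeta}^{r_2\zeta}S_t|U|(x_0)\,dt\le CN.
\end{equation}
By \eqref{k1} and \eqref{k2},
\begin{equation}\label{k3}
Lv(x_0)\ge\tfrac12\cG-C_1N\cF,\qquad\cG:=\int_{r_1}^{r_2}\!\!\int G\,d\omega\,\frac{dr}{r^2}\ge0 .
\end{equation}
We set $w=v/(C_1N)$. Then $Lw\ge-\cF$ everywhere.

\medskip
\noindent{\bf Step 2:} \emph{The gain.}
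Let $x_0\in M'$, and suppose $a(e,e)\le\theta\le\theta_\delta$ for a unit vector $e$. Now $\zeta=1$ near $x_0$, so $R=I$ and
\[
V(\omega,\omega)=\frac{d^2}{dr^2}u(\exp_{x_0}r\omega)+O(1).
\]
Therefore $\int_{r_1}^{r_2}V(\omega,\omega)\,dr\le C$ for each $\omega$. By Lemma \ref{gain}(2) and \eqref{k2},
\[
\int_{r_1}^{r_2}\!\!\int\widehat V(\omega,\omega)\,d\omega\,dr\le C\big(1+\delta N+C_\delta r_2^2\cG\big).
\]
By Lemma \ref{gain}(1),
\[
\frac{|\langle e,\omega\rangle|}{r}\le C\,\Big(\frac{G+\sqrt\theta}{r^2}\Big)^{1/2}\,\widehat V(\omega,\omega)^{1/2}.
\]
The integral of the left side against $d\omega\,dr$ is a dimensional constant times $N$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{k4}
N^2\le C_2\Big(\cG+\frac{\sqrt\theta}{r_1}\Big)\big(1+\delta N+C_\delta r_2^2\cG\big).
\end{equation}

We now choose the parameters. Let $K_1=2C_1K$, $N=3C_2(K_1+1)+1$ and $\delta=1/N$. Take $r_2\le r_0$ with $C_\delta r_2^2K_1N\le1$. Finally, let $r_1=r_2e^{-N}$ and $\theta=\min\{\theta_\delta,r_1^2\}$. If $\cG\le K_1N$, then \eqref{k4} gives $N^2\le3C_2(K_1N+1)<N^2$. So $\cG>K_1N$, and \eqref{k3} yields $Lw(x_0)\ge K-\cF$.
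\end{proof}

In a thin layer at the boundary we use an explicit function instead. For small $s>0$ let
\[
\Theta=m\varphi,\qquad m=1+se^{-d/s^2},\qquad\varphi=\sqrt{s^2+p^2}.
\]
On $\partial M$ we have $\varphi=s$ and $\nabla\varphi=0$, so that $\Theta_\nu=-1$.

\begin{proposition}\label{layer}
With $C$ independent of $s$, we have $|m\nabla\varphi|_F^2\le C(\cF+\cQ)$ and
\[
L\Theta\ge C^{-1}s^{-1/4}\,\mathbf 1_{\{d\le s^2\}}-C(\cF+\cQ)\qquad\text{on }\overline M.
\]
\end{proposition}

\begin{proof}
The first bound holds because $m\le2$ and $|\partial\varphi/\partial p|\le1$. Put $\rho=e^{-d/s^2}$. We use \eqref{dist} in the collar, and $\rho/s\le C$ outside it. For small $s$ this gives
\[
Lm=\frac\rho{s^3}|\nabla d|_F^2-\frac\rho sLd\ge\rho\Big(\frac3{4s^3}|\nabla d|_F^2+\frac\kappa{2s}\cF\Big)-C\cF.
\]
Next, $mL\varphi\ge s^2\varphi^{-3}|\nabla p|_F^2-C\cP$ by \eqref{LE}. Since $\varphi\ge s$,
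\[
2|\langle\nabla m,\nabla\varphi\rangle_F|\le\frac{2\rho}s|\nabla d|_F|\nabla p|_F\le\frac{\rho\varphi}{2s^3}|\nabla d|_F^2+2|\nabla p|_F^2 .
\]
With $t=\varphi/s\ge1$ we obtain
\begin{equation}\label{l1}
L\Theta\ge\rho t\Big(\frac1{4s^2}|\nabla d|_F^2+\frac\kappa2\cF\Big)+\frac1{st^3}|\nabla p|_F^2-C(\cF+\cQ).
\end{equation}

In the collar, $\nu=\nabla d$ is a unit vector, and $U\nu=\nabla p+Y$ with $|Y|\le C$. Let $T=(I+U^2)^{-1/2}$. The operator norms of $T$ and $TU$ are at most $1$, so
\[
1=|T\nu|^2+\langle TU\nu,T\nabla p\rangle+\langle T\nu,TUY\rangle\le C|T\nu|+|T\nabla p|.
\]
By \eqref{star}, $|\nabla d|_F^2+|\nabla p|_F^2\ge C^{-1}$. On $\{d\le s^2\}$ we have $\rho\ge e^{-1}$. So the positive terms in \eqref{l1} add up to at least $C^{-1}\big(t+1/(st^3)\big)\ge C^{-1}s^{-1/4}$ there.
\end{proof}

\section{Estimates of $u_{\nu\nu}$}\label{nn}

Let $\cM=\max_{\overline M}|U|$. We need only an upper bound for $u_{\nu\nu}$. The barrier argument follows Ma--Qiu \cite{MQ}; see also \cite{Guo,Lyu}.

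\begin{proposition}\label{normal}
For every $\delta>0$ there is $C(\delta)$ such that $u_{\nu\nu}\le\delta\cM+C(\delta)$ on $\partial M$.
\end{proposition}

\begin{proof}
Let $\beta\ge\max\{\kappa,1/d_0\}$ and $\rho=d-\beta d^2/2$. On $M_\beta=\{d\le1/(2\beta)\}$, by \eqref{dist},
\[
-L\rho\ge\frac\kappa4\cF+\frac\beta2|\nabla d|_F^2 .
\]
Write $\lambda^-=\lambda^-(U)$. Since $\sum f_i\lambda_i=\Psi$, we have $\sum f_i|\lambda_i|\le\Psi+2\lambda^-\cF$. Hence $Lp\ge-C_3(1+\lambda^-)\cF$ by \eqref{LE}. For $T=\delta\cM+T_0$ with $T_0>4C_3/\kappa$, we get
\[
L(p-T\rho)>\Big(\frac{\kappa\delta}4\cM-C_3\lambda^-\Big)\cF+\frac{\beta\delta}2\cM|\nabla d|_F^2 .
\]
Let $\delta'=\kappa\delta/(4C_3)$. Where $\lambda^-\le\delta'\cM$, the right side is non-negative. Elsewhere \eqref{H2} gives $|\nabla d|_F^2\ge c_{\delta'}\cF$. Since $\lambda^-\le\cM$, the right side is again non-negative once $\beta\delta c_{\delta'}\ge2C_3$.

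Fix such a $\beta$, and then take $T_0$ so large that $p\le T_0\rho$ on $\{d=1/(2\beta)\}$. The maximum principle gives $p\le T\rho$ in $M_\beta$, with equality on $\partial M$. Thus $u_{\nu\nu}=p_\nu\le T$ on $\partial M$.
\end{proof}

\section{A priori estimates of second order}\label{C2}

As in \cite{LTU}, we modify the Hessian so that its mixed components vanish on the boundary. Let
\[
W=\nabla^2u+\nabla d\otimes\nabla^2d(\nabla u,\cdot)+\nabla^2d(\nabla u,\cdot)\otimes\nabla d,
\]
and let $W=\nabla^2u$ if $\partial M=\emptyset$. The tensor $W-U$ satisfies \eqref{LE}. On $\partial M$ we have $W(\nu,\nu)=u_{\nu\nu}$, and $W(\nu,\tau)=\tau(p)=0$ for tangential $\tau$. Let $\mu(x)$ be the largest eigenvalue of $W$. By \eqref{basic}, $|U|\le n\mu+C$.

\begin{lemma}\label{max}
There is a constant $C_4$ with the following property. Let $\eta\in C^2(\overline M)$, and suppose $\mu e^\eta$ attains its maximum at $x_0$, with $\mu(x_0)\ge1$.
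\begin{enumerate}
\item If $x_0\in M$ and $\nabla\eta(x_0)=Y_1+Y_2$, then at $x_0$,
\[
\mu\big(L\eta-4|Y_2|_F^2-C_4\cF\big)\le C_4(1+|Y_1|^2)\cP.
\]
\item If $x_0\in\partial M$ and $\eta_\nu(x_0)\ge-\kappa/2$, then $\mu\le C_4$ or $\mu=u_{\nu\nu}$ at $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu=\mu(x_0)$, and let $\xi$ be a unit vector with $W\xi=\mu\xi$ at $x_0$. The tensor $Z=W-\mu e^{\eta(x_0)-\eta}g$ is non-positive on $\overline M$, and $Z\xi=0$ at $x_0$.

(1) Let $b=Y_1-\langle Y_1,\xi\rangle\xi$. Choose a local vector field $X$ with $X=\xi$ and $\nabla_zX=-\langle z,\xi\rangle b$ at $x_0$. Then $Z(X,X)$ has a maximum at $x_0$. With $a=F'(U(x_0))$, we find at $x_0$ that
\begin{equation}\label{m1}
\nabla_zW(\xi,\xi)=-\mu\langle\nabla\eta,z\rangle
\end{equation}
and, since $b\perp\xi$,
\begin{equation}\label{m2}
0\ge(LW)(\xi,\xi)+\mu\big(L\eta-|\nabla\eta|_F^2\big)-4\nabla_{a\xi}W(\xi,b)+2a(\xi,\xi)Z(b,b).
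\end{equation}
Note that $|U|+|Z|\le C\mu$ at $x_0$, and
\begin{equation}\label{m3}
\mu|a\xi|=|aW\xi|\le C\cP.
\end{equation}
So the last term of \eqref{m2} is $O(|b|^2\cP)$.

Let $H=\nabla_\xi U$. Differentiating \eqref{eq} twice, commuting derivatives and using \eqref{LE}, we get
\begin{equation}\label{m4}
(LW)(\xi,\xi)\ge-F''(H,H)-C\mu\cF.
\end{equation}
Commuting derivatives also gives, for all vectors $Y$ and $Y'$,
\begin{equation}\label{m5}
H(aY,Y')=\nabla_{aY}W(\xi,Y')+O(|Y||Y'|\cP).
\end{equation}

We apply Lemma \ref{rot} with $J=b\xi^T-\xi b^T$. We have
\begin{align*}
a:[J,H]&=2H(ab,\xi)-2H(a\xi,b),\\
a:[J,[J,U]]&=a:(J^2U+UJ^2)+2U(\xi,\xi)|b|_F^2+2U(b,b)a(\xi,\xi)\\
&\qquad-4U(\xi,b)a(\xi,b)\\
&=2\mu|b|_F^2+O(|b|^2\cP),
\end{align*}
where the last line uses \eqref{m3} and $|aU|\le\cP$. By \eqref{m5} and \eqref{m1},
\[
-F''(H,H)\ge4\mu\langle\nabla\eta,b\rangle_F+4\nabla_{a\xi}W(\xi,b)-2\mu|b|_F^2-C(1+|b|^2)\cP.
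\]
We insert this and \eqref{m4} into \eqref{m2}. The terms $\nabla_{a\xi}W(\xi,b)$ cancel, and
\[
\mu\big(L\eta-|\nabla\eta|_F^2+4\langle\nabla\eta,b\rangle_F-2|b|_F^2-C\cF\big)\le C(1+|b|^2)\cP.
\]
Finally write $\nabla\eta=b+Y_3$, where $Y_3=Y_2+\langle Y_1,\xi\rangle\xi$. Then
\begin{align*}
-|\nabla\eta|_F^2+4\langle\nabla\eta,b\rangle_F-2|b|_F^2&=|b+Y_3|_F^2-2|Y_3|_F^2\\
&\ge-4|Y_2|_F^2-4|Y_1|^2a(\xi,\xi).
\end{align*}
Now (1) follows from \eqref{m3}.

(2) Since $\nu$ is an eigenvector of $W$, either $\mu=u_{\nu\nu}$ or $\xi$ is tangential. Suppose the latter. Because $p=0$ on $\partial M$, we have $\nabla^2p(\xi,\xi)=-\II(\xi,\xi)u_{\nu\nu}$. On the other hand, differentiating $p=\langle\nabla u,\nabla d\rangle$ twice and using $W\xi=\mu\xi$,
\[
\nabla^2p(\xi,\xi)=\nabla_\nu\nabla^2u(\xi,\xi)-2\mu\,\II(\xi,\xi)+O(1).
\]
Also $\nabla_\nu W(\xi,\xi)=\nabla_\nu\nabla^2u(\xi,\xi)$, because $\langle\nabla d,\xi\rangle=0$ and $\nabla^2d(\nu,\cdot)=0$. Since $u_{\nu\nu}\le\mu$,
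\[
\nabla_\nu W(\xi,\xi)=\II(\xi,\xi)(2\mu-u_{\nu\nu})+O(1)\ge\kappa\mu-C.
\]
By maximality, $0\ge\nabla_\nu Z(\xi,\xi)=\nabla_\nu W(\xi,\xi)+\mu\eta_\nu\ge\kappa\mu/2-C$.
\end{proof}

\begin{theorem}\label{second}
We have $\|u\|_{C^2(\overline M)}\le C$.
\end{theorem}

\begin{proof}
We take
\[
\eta=-Au+B|\nabla u|^2+B^2\Theta+w,
\]
and split its gradient into
\[
Y_1=-A\nabla u+B^2\varphi\nabla m+\nabla w,\qquad Y_2=B\nabla|\nabla u|^2+B^2m\nabla\varphi.
\]
If $\partial M=\emptyset$, the terms coming from $\Theta$ are omitted, and $M'=M$ below.

By \eqref{Lu} and Proposition \ref{layer}, we can fix $B\in(0,1)$, independent of $s$ and with $B^2\le\kappa/2$, such that
\[
L\big(B|\nabla u|^2+B^2\Theta\big)-4|Y_2|_F^2\ge\frac B2\cQ-\cF+\frac{B^2}{C}s^{-1/4}\,\mathbf 1_{\{d\le s^2\}}.
\]
Next let $A=(C_4+3)/\epsilon_0$ and $K=A\Lambda$. Fix $s$ so small that $B^2s^{-1/4}/C\ge K$. Finally, let $w$ and $\theta$ be given by Proposition \ref{key} for this $K$ and $M'=\{d\ge s^2\}$. All parameters are now fixed, and $|\eta|+|Y_1|\le C$.

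By \eqref{Lu}, at every point of $M$ we have
\[
L\eta-4|Y_2|_F^2-C_4\cF\ge\cF+\frac B2\cQ-K.
\]
The term $-K$ can be dropped, except at points where $(F^{ij})\ge\theta I$. At such points $\cQ\ge\theta|U|^2$. Hence at every point of $M$,
\begin{equation}\label{alt}
\text{either}\quad|U|^2\le\frac{4K}{B\theta}\qquad\text{or}\quad L\eta-4|Y_2|_F^2-C_4\cF\ge\cF+\frac B4\cQ.
\end{equation}

Let $\mu e^\eta$ attain its maximum at $x_0$. We may assume $\mu(x_0)\ge1$. Since $\eta$ is bounded, $\cM\le C_5\mu(x_0)$.

If $x_0\in M$, then \eqref{alt}, Lemma \ref{max}(1) and $\cP\le2(\cF+\cQ)$ give $\mu(x_0)\le C$.

Suppose $x_0\in\partial M$. On $\partial M$ the vector $\nabla u$ is tangential, and $(|\nabla u|^2)_\nu=2\II(\nabla u,\nabla u)\ge0$. So $\eta_\nu\ge-B^2\ge-\kappa/2$. By Lemma \ref{max}(2), either $\mu(x_0)\le C_4$ or $\mu(x_0)=u_{\nu\nu}(x_0)$. In the second case, Proposition \ref{normal} with $\delta=1/(2C_5)$ gives $\mu(x_0)\le\frac12\mu(x_0)+C$.

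In all cases $\cM\le C$.
\end{proof}

\section{Existence and uniqueness theorem}\label{exist}

By Lemma \ref{alg}, Theorem \ref{thm1} is a special case of Theorem \ref{thm2}.

\begin{proof}[Proof of Theorem \ref{thm2}]
As in Section \ref{pre}, we assume $\phi=0$ and $\chi\in\Gamma$. We first note that if $h\in C^2(\overline M)$ and $h_\nu=0$, then $\nabla^2h\le0$ at any maximum point of $h$. This includes boundary points, since $\nabla h$ vanishes there as well.

Suppose $(u_1,c_1)$ and $(u_2,c_2)$ are two solutions. Then $h=u_1-u_2$ satisfies a linear elliptic equation $a^{ij}h_{ij}=e^\psi(e^{c_1}-e^{c_2})$, with $h_\nu=0$. Evaluating at a maximum and a minimum gives $c_1=c_2$. By the strong maximum principle and the Hopf lemma, $h$ is constant. This proves uniqueness, and it uses only the ellipticity of $F$.

For existence, consider for $0\le t\le1$ the problems
\begin{equation}\label{path}
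F(\chi+\nabla^2u)=\Psi_t:=e^{t\psi+c}F(\chi)^{1-t},\qquad u_\nu=0,\qquad\int_Mu=0.
\end{equation}
At $t=0$ the pair $(u,c)=(0,0)$ is a solution. The linearization at a solution is $(h,\gamma)\mapsto Lh-\gamma\Psi_t$. It maps $\{h\in C^{2,\alpha}:h_\nu=0,\ \int h=0\}\times\mathbb R$ to $C^\alpha$, and it is Fredholm of index zero. It is injective by the argument just given. So the set of $t$ for which \eqref{path} has an admissible solution is open. These solutions are smooth by Schauder theory.

Evaluating \eqref{path} at a maximum and a minimum of $u$ gives $|c|\le\max|\psi-\log F(\chi)|$. Hence \eqref{eq} holds with $\Lambda$ independent of $t$, and Theorem \ref{second} bounds $\|u\|_{C^2}$. Since $F=0$ on $\partial\Gamma$, the matrices $U$ stay in a compact subset of $\Gamma$, on which $F$ is concave and uniformly elliptic. For such equations with a Neumann condition, a $C^2$ bound implies a global $C^{2,\alpha}$ bound. This is the theorem of Evans \cite{Ev} and Krylov \cite{Kr} in the interior, and of Lieberman--Trudinger \cite{LT} at the boundary. So the set of solvable $t$ is also closed, and it contains $t=1$.
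\end{proof}

\appendix
\section{Optimality of the ellipticity condition}\label{app}

\begin{proof}[Proof of Theorem \ref{thm3}]
On $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, with coordinates $(x,y)\in\mathbb T\times\mathbb T^{n-1}$, take
\[
g=dx^2+e^{-\frac15\cos x}|dy|^2 .
\]
Let $h(x)=e^{-\alpha\psi}$ be smooth and even, with $h\ge h(0)=n-1$, and with $h\ge K$ on $[x_0,\pi]$. The constants $x_0\in(0,1]$ and $K$ are chosen below.

Suppose $(u,c)$ is a smooth admissible solution. By the uniqueness proved in Section \ref{exist}, $u$ is an even function of $x$ alone. Put $z=u'$. The equation reads
\[
(1+z')^{-\alpha}+(n-1)\Big(1+\frac{z\sin x}{10}\Big)^{-\alpha}=e^{-\alpha c}h(x),\qquad z(0)=z(\pi)=0 .
\]
Admissibility gives $z'>-1$, so $|z|\le\pi$ on $[0,\pi]$. Evaluating at $x=0$ gives $e^{-\alpha c}>1$. Below, $C$ depends only on $n$ and $\alpha$.

At points of $(0,1]$ where $z>0$, we have
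\[
(1+z')^{-\alpha}\ge(n-1)\Big(1-\Big(1+\frac{z\sin x}{10}\Big)^{-\alpha}\Big)\ge\frac{xz}C .
\]
So $z^{1/\alpha}z'\le Cx^{-1/\alpha}$ there. Since $\alpha>1$, we can integrate from $0$ and obtain $\max\{z,0\}^{1+1/\alpha}\le Cx^{1-1/\alpha}$ on $[0,1]$. We fix $x_0$ so small that this forces $z(x_0)\le1$.

On $[x_0,\pi]$ we have $(1+z')^{-\alpha}\ge K-C$. We fix $K$ so large that this forces $z'\le-\frac12$. Then $z(\pi)\le1-\frac12(\pi-1)<0$, a contradiction.
\end{proof}

\end{document}
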